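\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,left=3cm,right=3cm,top=3cm,bottom=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\bA}{{\mathbf A}}
\newcommand{\bB}{{\mathbf B}}
\newcommand{\bQ}{{\mathbf Q}}

\begin{document}

\title[Matsaev's inequality on $L^p$-spaces]
{On the failure of Matsaev's inequality, with any constant, for contractions on $L^p$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

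\begin{abstract}
Let $1<p<\infty$, $p\neq2$, and let $R$ be the shift on $\ell^p(\Z)$. Matsaev conjectured that $\|P(T)\|\le\|P(R)\|$ for every contraction $T$ on $L^p$ and every polynomial $P$. We show that this is false for every such $p$, and that it remains false with any multiplicative constant. More precisely, there is a contraction on $\ell^p$ for which the loss in degree $N$ is at least of order $\log\log N$. For polynomials with matrix coefficients, the exact order of the loss is $\log N$. The proof rests on a way of simulating arbitrary matrices by Fourier multipliers.
\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be a linear contraction on a complex space $L^p$, $1<p<\infty$, over a $\sigma$-finite measure space. We are interested in the size of $\|P(T)\|$ when $P$ is a polynomial. We denote by $R$ the right shift on $\ell^p(\Z)$, so that $\|P(R)\|$ is the norm of $P$ as a Fourier multiplier on $\ell^p(\Z)$.

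\medskip

We begin with the history of the problem. When $p=2$, von Neumann's inequality says that
\begin{equation}\label{matsaev}
\|P(T)\|\le \|P(R)\|\quad\text{for every polynomial }P.
\end{equation}
Matsaev conjectured that \eqref{matsaev} holds for every $p$, see \cite{Nikolski}. This is true when $T$ is positive, and more generally when $T$ is dominated by a positive contraction. Indeed, such operators dilate to invertible isometries of $L^p$-spaces, to which transference applies; see Akcoglu and Sucheston \cite{AS}, Coifman, Rochberg and Weiss \cite{CRW} and Peller \cite{Peller81}. In 2011, Drury \cite{Drury} found, with the help of a computer, a $2\times2$ matrix which violates \eqref{matsaev} for $p=4$.

\medskip

For the purposes of functional calculus, the value of the constant in \eqref{matsaev} is immaterial. What one needs is a constant $C$, possibly depending on $T$, such that
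\begin{equation}\label{weak-matsaev}
\|P(T)\|\le C\|P(R)\|\quad\text{for every polynomial }P.
\end{equation}
Following Arhancet and Le Merdy \cite{ALM}, $T$ is then called \emph{$p$-polynomially bounded}. Every contraction on a finite dimensional space has this property, so Drury's example does not decide whether all contractions on $L^p$ have it. To the best of our knowledge, that question was open for every $p\ne2$. In the positive direction, Haase's extension \cite{Haase} of a theorem of Peller \cite{Peller82} gives \eqref{weak-matsaev} with $C=O(\log N)$ for polynomials of degree at most $N$.

\medskip

Functions of the shift are also nearly extremal under resolvent conditions. Set $\tau_p:=|\frac12-\frac1p|$. Arnold and Cuny \cite{AC} proved that the powers of a strongly Kreiss bounded operator on $L^p$ grow at most like $N^{\tau_p}$, up to a power of $\log N$. Building on \cite{LN}, they also showed that a M\"obius transform $V$ of $R$ is strongly Kreiss bounded and satisfies $\|V^N\|\asymp N^{\tau_p}$.

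\medskip

That example is our starting point. When $p\neq2$, the convolution operator $V^N/\|V^N\|$ has norm one while its square is almost zero, which cannot happen when $p=2$. Using this phenomenon on finite groups, we obtain the following theorem.

\begin{theorem}\label{main-theorem}
Let $1<p<\infty$, $p\ne2$. There exist a contraction $T$ on $\ell^p(\N)$ and $c_p>0$ with the following property. For every $N\ge3$, there is a non-zero polynomial $P$ of degree at most $N$ such that
\begin{equation}\label{main-estimate}
\|P(T)\|\ge c_p\,(\log\log N)\,\|P(R)\|\, .
\end{equation}
In particular, $T$ is not $p$-polynomially bounded.
\end{theorem}

\noindent{\bf Remarks.} The operator $T$ is explicit. It is a direct sum of real nilpotent matrices having at most two non-zero entries in each row and in each column. The polynomials have real coefficients. The range of $p$ cannot be enlarged, since \eqref{matsaev} is true for $p\in\{1,2,\infty\}$.

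\medskip

We do not know whether $\log\log N$ is the true order in \eqref{main-estimate}. For matrix coefficients we can determine the order exactly. If $\bB(z)=\sum_l B_lz^l$, where the $B_l$ act on an $L^p$-space, we set $\bB(T):=\sum_lB_l\otimes T^l$, acting on the $L^p$-space of the product measure.

\begin{proposition}\label{matrix}
Let $1<p<\infty$, $p\neq2$. For $N\ge1$, let $M_p(N)$ be the least constant such that $\|\bB(T)\|\le M_p(N)\|\bB(R)\|$ for every contraction $T$ on an $L^p$-space, every $d\ge1$ and every polynomial $\bB$ of degree at most $N$ with coefficients in $B(\ell^p_d)$. There exists $c_p>0$ such that
$$
c_p\log(N+1)\le M_p(N)\le 8+6\log_2N\, .
$$
\end{proposition}

The upper bound is obtained by the method of Peller and Haase, and only the lower bound is new. It comes from the classical fact that the Hilbert matrix is bounded while its triangular part is not, see \cite{KP}. A related effect was found by Hartz \cite{Hartz}: on Hilbert space, von Neumann's inequality fails by an unbounded factor when the coefficients are operators that merely commute with $T$.

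\medskip

The main difficulty is to pass from matrix to scalar coefficients. For that purpose we show that, when $p\neq2$, the commutative algebra of Fourier multipliers contains linear copies of all the spaces $B(\ell^p_d)$, in a way that is stable under tensor products (Proposition \ref{embedding}). Nothing of the kind is true for $p=2$.

\medskip

The paper is organized as follows. Section 2 contains the results on convolution operators. Theorem \ref{main-theorem} is proved in Section 3 and Proposition \ref{matrix} in Section 4. In Section 5 we give a polynomial with four terms which violates \eqref{matsaev}, as well as its noncommutative version, and we apply the theorem to dilations and semigroups. One technical lemma is proved in the Appendix.

\section{Auxiliary results}

In this section $1<p<2$, $q=p/(p-1)$ and
$$
\tau:=\tau_p=\frac1p-\frac12=\frac12-\frac1q\, .
$$
The symbol $C_p$ stands for a constant depending only on $p$, whose value may change from one occurrence to the next. If $X$ and $Y$ are $L^p$-spaces, $X\otimes Y$ is the $L^p$-space of the product measure. By Fubini's theorem, $\|A\otimes B\|=\|A\|\|B\|$ for operators between $L^p$-spaces. The transpose of $A$ is denoted by $A^\top$.

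\medskip

By a \emph{binary group} we mean a finite dimensional vector space $G$ over the field $\F_2$. For $x\in G$, let $\rho_x$ be the translation by $x$ and let $\delta_x$ be the indicator function of $\{x\}$. A \emph{convolution operator} on $G$ is a linear combination of translations or, equivalently, an operator which is diagonal in the basis of characters. Since $x=-x$, such an operator is its own transpose. Its norm on $L^p(G)$ does not depend on the normalization of the Haar measure.

\medskip

Fix $k\ge1$ and set $J:=\F_2^k$. We shall construct two families of convolution operators indexed by $J$. The first one behaves like a row of matrix units. It is made of the classical quadratic phases, which are finite analogues of the powers of $V$.

\begin{lemma}\label{row}
There exist a binary group $G_2$, equipped with the counting measure, with $\dim G_2\le C_pk$, and convolution operators $(\beta_j)_{j\in J}$ on $G_2$, such that $\|\beta_j\delta_0\|_p=1$ for every $j\in J$ and
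$$
\Big\|\sum_{j\in J}\beta_ju_j\Big\|_p\le\sqrt2\,\Big(\sum_{j\in J}\|u_j\|_p^p\Big)^{1/p},\quad u_j\in L^p(G_2)\, .
$$
\end{lemma}

\begin{proof}
Let $\K$ be the field with $m=2^r$ elements, where $r=\lceil k/(2\tau)\rceil$. Then $m^{2\tau}\ge2^k$ and $m>2^k$. Let $G_2:=\K^2$ and let $\chi$ be a non-trivial additive character of $\K$. For $\lambda\in\K$, let $W_\lambda$ be the operator which multiplies the character $(x,y)\mapsto\chi(x\xi+y\eta)$ by $\chi(\lambda\xi\eta)\in\{-1,1\}$. It is unitary and self-adjoint on $L^2(G_2)$, and $W_\lambda W_\mu=W_{\lambda+\mu}$. For $\lambda\ne0$, its kernel is
$$
W_\lambda\delta_0(x,y)=\frac1{m^2}\sum_{\xi,\eta\in\K}\chi(\lambda\xi\eta+x\xi+y\eta)=\frac1m\,\chi(xy/\lambda)\, .
$$
Hence $\|W_\lambda\|_{L^1\to L^\infty}=1/m$, and the Riesz--Thorin theorem gives $\|W_\lambda\|_{L^p\to L^q}\le m^{-2\tau}$.

Choose distinct non-zero elements $(\lambda_j)_{j\in J}$ of $\K$ and set $\beta_j:=m^{-2\tau}W_{\lambda_j}$. Then $\|\beta_j\delta_0\|_p=m^{-2\tau-1+2/p}=1$. On $G_2$ we have $\|u\|_2\le\|u\|_p\le m^{2\tau}\|u\|_2$. Since $\lambda_i+\lambda_j\ne0$ for $i\ne j$, we obtain
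\begin{align*}
\Big\|\sum_j\beta_ju_j\Big\|_p^2&\le\Big\|\sum_jW_{\lambda_j}u_j\Big\|_2^2
\le\sum_j\|u_j\|_2^2+m^{-2\tau}\sum_{i\neq j}\|u_i\|_p\|u_j\|_p\\
&\le2\sum_j\|u_j\|_p^2\le2\Big(\sum_j\|u_j\|_p^p\Big)^{2/p}. \qedhere
\end{align*}
\end{proof}

The second family has to behave like a column of matrix units, and this is more delicate. We use a set of frequencies which is a union of cosets in two different ways, like a doubly ruled quadric. The role of the affine subspaces contained in a quadric is familiar from restriction theory over finite fields, see \cite{MT}.

\medskip

Let $r\ge1$, $H_1:=\F_2^r$ and $H_2:=\F_2^{2r}$. These groups have $m_1:=m:=2^r$ and $m_2:=m^2$ elements. Let $\Omega$ be the binary group of all triples $\omega=(x,y,M)$, where $x\in H_1$, $y\in H_2$ and $M:H_1\to H_2$ is linear. We equip $\Omega$ with the uniform probability. For $(a,b)\in H_1\times H_2$, set
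$$
\chi_{a,b}(\omega):=(-1)^{x\cdot a+y\cdot b+(Ma)\cdot b}\, .
$$
These are pairwise distinct characters of $\Omega$. Let $\Pi_a$ be the orthogonal projection onto the span of $\{\chi_{a,b}:b\in H_2\}$, and let $\Pi'_b$ be the orthogonal projection onto the span of $\{\chi_{a,b}:a\in H_1\}$. They are convolution operators. Their ranges consist, respectively, of all the functions of the form
\begin{equation}\label{ranges}
(-1)^{x\cdot a}\,\phi(y+Ma)\qquad\text{and}\qquad(-1)^{y\cdot b}\,\phi(x+M^\top b)\, .
\end{equation}
Thus each of them is a conditional expectation conjugated by a unimodular function, hence a contraction on $L^\infty(\Omega)$. Interpolating with Bessel's inequality, we get
\begin{equation}\label{bessel}
\sum_{a\in H_1}\|\Pi_a\varphi\|_q^q\le\|\varphi\|_q^q\quad\text{and}\quad
\sum_{b\in H_2}\|\Pi'_b\varphi\|_q^q\le\|\varphi\|_q^q,\quad\varphi\in L^q(\Omega)\, .
\end{equation}

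The next lemma says that the two families of projections cannot produce large values at the same place. Its proof is given in the Appendix.

\begin{lemma}\label{technical}
There exist $C,\gamma>0$, depending only on $p$, such that for all functions $u_a$ in the range of $\Pi_a$ and $v_b$ in the range of $\Pi'_b$,
$$
\Big\|m_1^{-2\tau}\sum_{a\in H_1}u_a+m_2^{-2\tau}\sum_{b\in H_2}v_b\Big\|_q
\le(1+Cm^{-\gamma})\Big(\sum_{a}\|u_a\|_q^q+\sum_{b}\|v_b\|_q^q\Big)^{1/q}.
$$
\end{lemma}

\begin{corollary}\label{column}
There exist a binary group $G_1$ with $\dim G_1\le C_pk^2$, convolution operators $(\alpha_i)_{i\in J}$ on $G_1$ and unit vectors $g$ and $(f_i)_{i\in J}$ in $L^p(G_1)$, such that $\alpha_if_i=g$ for every $i\in J$ and
\begin{equation}\label{column-bound}
\Big(\sum_{i\in J}\|\alpha_iu\|_p^p\Big)^{1/p}\le{\rm e}\,\|u\|_p,\quad u\in L^p(G_1)\, .
\end{equation}
\end{corollary}

\begin{proof}
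Let $r\ge1$ be the least integer such that $C2^{-\gamma r}\le1/k$, with $C$ and $\gamma$ as in Lemma \ref{technical}. Let $G_0:=\Omega\times H_1\times H_2$, with the counting measure on the last two factors, and define
$$
\alpha_1:=m_1^{-2\tau}\sum_{a\in H_1}\Pi_a\otimes\rho_a\otimes I,\qquad
\alpha_2:=m_2^{-2\tau}\sum_{b\in H_2}\Pi'_b\otimes I\otimes\rho_b\, .
$$
Let $\varphi_1,\varphi_2\in L^q(G_0)$. At the point $(a',b')\in H_1\times H_2$, the function $\alpha_1\varphi_1+\alpha_2\varphi_2$ is equal to
$$
m_1^{-2\tau}\sum_a\Pi_a\varphi_1(\cdot,a'+a,b')+m_2^{-2\tau}\sum_b\Pi'_b\varphi_2(\cdot,a',b'+b)\, .
$$
We apply Lemma \ref{technical}, sum the $q$-th powers over $(a',b')$, translate the summation variables and use \eqref{bessel}. This gives
$$
\|\alpha_1\varphi_1+\alpha_2\varphi_2\|_q\le(1+1/k)\big(\|\varphi_1\|_q^q+\|\varphi_2\|_q^q\big)^{1/q}\, .
$$
By duality, the map $u\mapsto(\alpha_1u,\alpha_2u)$ has norm at most $1+1/k$ from $L^p(G_0)$ to $\ell^p_2\otimes L^p(G_0)$.

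Next, consider the unit vector $g(\omega,a,b):=(m_1m_2)^{-1/p}\chi_{a,b}(\omega)$ of $L^p(G_0)$, and set
\begin{align*}
f_1(\omega,a,b)&:=m_1^{2\tau}\,\delta_0(a)\sum_{a'\in H_1}g(\omega,a',b),\\
f_2(\omega,a,b)&:=m_2^{2\tau}\,\delta_0(b)\sum_{b'\in H_2}g(\omega,a,b')\, .
\end{align*}
We have $(\alpha_1f_1)(\cdot,a,b)=m_1^{-2\tau}\Pi_af_1(\cdot,0,b)=g(\cdot,a,b)$. The function $|\sum_{a'}\chi_{a',b}|$ equals $m_1$ on the set $\{x+M^\top b=0\}$, which has probability $1/m_1$, and vanishes elsewhere. Therefore
$$
\|f_1\|_p=m_1^{2\tau}\,(m_1m_2)^{-1/p}\,m_1^{1-1/p}\,m_2^{1/p}=1\, .
$$
In the same way, $\alpha_2f_2=g$ and $\|f_2\|_p=1$.

Finally, let $G_1:=G_0^k$ and identify the set $J$ with $\{1,2\}^k$. We take the operators $\alpha_{i_1}\otimes\dots\otimes\alpha_{i_k}$, the vectors $f_{i_1}\otimes\dots\otimes f_{i_k}$ and the vector $g^{\otimes k}$. The map estimated in \eqref{column-bound} is then the $k$-th tensor power of $u\mapsto(\alpha_1u,\alpha_2u)$, so its norm is at most $(1+1/k)^k\le{\rm e}$. Since $r\le C_p\log(2k)$, we have $\dim G_1=k(2r^2+6r)\le C_pk^2$.
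\end{proof}

Multiplying the row by the column, we obtain all matrices.

\begin{proposition}\label{embedding}
Let $d\le2^k$. There exist a binary group $G$ with $\dim G\le C_pk^2$ and a linear map $\Phi$ from $B(\ell^p_d)$ to the convolution operators on $G$ with the following property. For all $B_0,\dots,B_n\in B(\ell^p_d)$ and all bounded operators $S_0,\dots,S_n$ on an $L^p$-space,
\begin{equation}\label{complete}
\Big\|\sum_lB_l\otimes S_l\Big\|\le\Big\|\sum_l\Phi(B_l)\otimes S_l\Big\|\le4\,\Big\|\sum_lB_l\otimes S_l\Big\|\, .
\end{equation}
\end{proposition}

\begin{proof}
Adding zero rows and columns, we may assume that the matrices are indexed by $J$. Let $G:=G_1\times G_2\times J\times J$, with the counting measure on $J$, and set
$$
\Phi(B):=\sum_{i,j\in J}B_{ji}\;\alpha_i\otimes\beta_j\otimes\rho_i\otimes\rho_j\, .
$$
Then $\Phi(B)=\mathcal R\,(B\otimes I)\,\mathcal C$, where
$$
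\mathcal Cu:=\big((\alpha_i\otimes I\otimes\rho_i\otimes I)u\big)_{i\in J},\qquad
\mathcal R(u_j)_{j\in J}:=\sum_{j\in J}(I\otimes\beta_j\otimes I\otimes\rho_j)u_j\, .
$$
Since translations are isometries, Corollary \ref{column} and Lemma \ref{row} give $\|\mathcal C\|\le{\rm e}$ and $\|\mathcal R\|\le\sqrt2$. The operators $\mathcal C$ and $\mathcal R$ do not depend on $B$, and ${\rm e}\sqrt2<4$. This proves the second inequality in \eqref{complete}.

Let $g^*\in L^q(G_1)$ and $h_j^*\in L^q(G_2)$ be unit vectors with $\langle g,g^*\rangle=\langle\beta_j\delta_0,h_j^*\rangle=1$. Define $\iota:\ell^p(J)\to L^p(G)$ and $\pi:L^p(G)\to\ell^p(J)$ by
$$
\iota\delta_i:=f_i\otimes\delta_0\otimes\delta_i\otimes\delta_0,\qquad
(\pi u)(j):=\langle u,\,g^*\otimes h_j^*\otimes\delta_0\otimes\delta_j\rangle\, .
$$
Both maps are contractions, since each is built from unit vectors with disjoint supports. The last two coordinates of $G$ select a single term of $\Phi(B)$, namely
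$$
(\pi\Phi(B)\iota\delta_i)(j)=B_{ji}\,\langle\alpha_if_i,g^*\rangle\,\langle\beta_j\delta_0,h_j^*\rangle=B_{ji}\, .
$$
Hence $\pi\Phi(B)\iota=B$ for every $B$, which proves the first inequality.
\end{proof}

The last result of this section replaces convolution operators by scalars. Let $S$ be a contraction on an $L^p$-space $Y$ and let $L\ge2$. We denote by $S^{1/L}$ the contraction on $\ell^p(\{0,\dots,L-1\};Y)$ given by
$$
S^{1/L}(y_0,\dots,y_{L-1}):=(Sy_{L-1},y_0,\dots,y_{L-2})\, .
$$
The polynomial below is obtained by a standard lifting of multipliers, in the spirit of Jodeit \cite{Jodeit}.

\begin{lemma}\label{root}
Let $G=\F_2^D$ and let $\bA(z)=\sum_{l=0}^nA_lz^l$, where the $A_l$ are convolution operators on $G$. Let $K\ge6$ be an even integer and $L:=K^D$. There exists a scalar polynomial $P$ of degree less than $(n+1)L$ such that
\begin{enumerate}
\item[(i)] for every Banach space $Z$,
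$$\|P(R)\otimes I_Z\|_{B(\ell^p(\Z;Z))}\le\|\bA(R)\otimes I_Z\|_{B(\ell^p(G\times\Z;Z))}\,;$$
\item[(ii)] for every contraction $S$ on an $L^p$-space $Y$,
$$\|P(S^{1/L})\|\ge(1-4/K)^{D/p}\,\|\bA(S)\|\, .$$
\end{enumerate}
\end{lemma}

\begin{proof}
Write $A_l=\sum_{x\in G}k_l(x)\rho_x$. Viewing $x\in G$ as an element of $\{0,1\}^D$, set $\nu(x):=\sum_{h=1}^Dx_hK^{h-1}$. Let $\nu_0:=2\nu(1,\dots,1)$ and $j(x,y):=\nu_0+\nu(x)-\nu(y)$. For $0\le i<L$, let $\sigma(i)\in G$ be the list of the parities of the $D$ digits of $i$ in base $K$. The digits of $j(x,y)$ belong to $\{1,2,3\}$, and $\sigma(j(x,y))=x+y$. Define
\begin{equation}\label{def-P}
P(z):=\sum_{l=0}^n2^{-D}\sum_{x,y\in G}k_l(x+y)\,z^{lL+j(x,y)}\, .
\end{equation}

Let us prove (i). Equip $G$ with the uniform probability. For $u\in\ell^p(\Z;Z)$ and $v\in L^p(G;\ell^p(\Z;Z))$, set
$$
(\iota u)(y):=R^{-\nu(y)}u,\qquad\pi v:=2^{-D}\sum_{x\in G}R^{\nu_0+\nu(x)}v(x)\, .
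$$
These maps are contractions, and $P(R)\otimes I_Z=\pi\,(\bA(R^L)\otimes I_Z)\,\iota$. Splitting $\Z$ into residue classes shows that $R^L$ is a direct sum of $L$ copies of $R$, and (i) follows.

Let us prove (ii). Write $T:=S^{1/L}$. Given $u:G\to Y$, set $\tilde u(i):=u(\sigma(i))$ for $0\le i<L$. Call $i$ \emph{good} if all its $D$ digits are at least $4$. If $i$ is good, subtracting $j(x,y)$ from $i$ involves no borrowing. Hence $0\le i-j(x,y)<L$ and
$$
\big(T^{lL+j(x,y)}\tilde u\big)(i)=S^l\tilde u\big(i-j(x,y)\big)=S^lu(\sigma(i)+x+y)\, .
$$
It follows that $(P(T)\tilde u)(i)=(\bA(S)u)(\sigma(i))$ for every good $i$. Each fibre of $\sigma$ has $(K/2)^D$ elements, of which $(K/2-2)^D$ are good. Consequently, for $u\neq0$,
$$
\frac{\|P(T)\tilde u\|^p}{\|\tilde u\|^p}\ge\Big(1-\frac4K\Big)^D\,\frac{\|\bA(S)u\|^p}{\|u\|^p}\, ,
$$
and we take the supremum over $u$.
\end{proof}

\section{Proof of Theorem \ref{main-theorem}}

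By Section 2, it is enough to find a counterexample with matrix coefficients, keeping track of the size of the matrices. We insert contractions on both sides of the Hilbert matrix $(1/(t-s))_{t\neq s}$ so as to make the entries with $t<s$ negligible. The triangular part of the resulting matrix is then bounded. After that, we choose $S$ so that it compensates exactly for the inserted contractions when $s<t$.

\begin{lemma}\label{key}
Let $1<p<2$, $n\ge1$ and $d:=(n+1)2^n$. There exist a nilpotent contraction $S$ on $\ell^p_d$ and a polynomial $\bB$ of degree $n$ with coefficients in $B(\ell^p_d)$ such that
$$
\|\bB(R)\|\le C_p\qquad\text{and}\qquad\|\bB(S)\|\ge\tfrac12\log(n+1)\, .
$$
\end{lemma}

\begin{proof}
Consider the symmetric matrix
$$
F:=2^{-1/p}\begin{pmatrix}1&1\\1&-1\end{pmatrix}.
$$
The matrix $2^{1/p}F$ has norm $2$ on $\ell^1_2$ and $\sqrt2$ on $\ell^2_2$, so $F$ is a contraction on $\ell^p_2$. Its columns are unit vectors of $\ell^p_2$, and
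\begin{equation}\label{square}
F^2=\eta I,\quad\text{where }\eta:=2^{-2\tau}<1\, .
\end{equation}
Let $E:=(\ell^p_2)^{\otimes n}$ and let $F_j$ be the operator $F$ acting on the $j$-th factor. For $0\le s\le t\le n$, set $F_{s,t}:=F_{s+1}\cdots F_t$, with $F_{s,s}=I$. These are commuting symmetric contractions on $E$.

We identify $\ell^p_d$ with $Y:=\ell^p(\{0,\dots,n\})\otimes E$, and we agree that $\delta_s=0$ for $s>n$. For $0\le s\le n$, $1\le l\le n$ and $v\in E$, define
$$
S(\delta_s\otimes v):=\delta_{s+1}\otimes F_{s+1}v,\qquad
B_l(\delta_s\otimes v):=\frac1l\,\delta_{s+l}\otimes F_{s+l,n}F_{0,s}v\, .
$$
Then $S$ is a nilpotent contraction. Let $\bB(z):=\sum_{l=1}^nB_lz^l$.

\medskip

We first estimate $\bB(R)$. The invertible isometry $\delta_s\otimes v\otimes u\mapsto\delta_s\otimes v\otimes R^su$ of $Y\otimes\ell^p(\Z)$ conjugates $B_l\otimes I$ to $B_l\otimes R^l$, for every $l$. Hence $\|\bB(R)\|=\|\bB(1)\|$. Let $\mathcal H$ be the operator on $Y$ with block entries
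$$
\mathcal H_{ts}:=\frac{F_{t,n}F_{0,s}}{t-s}\quad(t\ne s),\qquad\mathcal H_{tt}:=0\, .
$$
It is the product of the block diagonal contraction $(F_{t,n})_t$, of the Hilbert matrix tensored with $I_E$, and of the block diagonal contraction $(F_{0,s})_s$. By the theorem of M.~Riesz, the Hilbert matrix is bounded on $\ell^p(\Z)$, so that $\|\mathcal H\|\le C_p$.

The operator $\bB(1)$ is the part of $\mathcal H$ where $s<t$. When $t<s$, the product $F_{t,n}F_{0,s}$ contains $F_j^2$ for each $j\in(t,s]$. By \eqref{square}, its norm is at most $\eta^{s-t}$. Summing over the diagonals, we get
$$
\|\bB(R)\|=\|\bB(1)\|\le\|\mathcal H\|+\sum_{l\ge1}\frac{\eta^l}l\le C_p\, .
$$

\medskip

We turn to $\bB(S)$. Identify $Y\otimes Y$ with the space of $d\times d$ matrices, normed by the $\ell^p$-norm of the entries. Then $B_l\otimes S^l$ acts by $X\mapsto B_lX(S^\top)^l$. In particular, $\bB(S)$ maps the identity matrix, whose norm is $d^{1/p}$, to
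$$
X_0:=\sum_{l=1}^nB_l(S^\top)^l\, .
$$
We have $(S^\top)^l(\delta_t\otimes v)=\delta_{t-l}\otimes F_{t-l,t}v$ if $l\le t$, and $(S^\top)^l(\delta_t\otimes v)=0$ otherwise. Since $F_{t,n}F_{0,t-l}F_{t-l,t}=F_{0,n}$, this yields
$$
X_0(\delta_t\otimes v)=h_t\,\delta_t\otimes F_{0,n}v,\qquad\text{where }h_t:=\sum_{l=1}^t\frac1l\, .
$$
All the columns of $F_{0,n}=F^{\otimes n}$ are unit vectors. Therefore
$$
\|\bB(S)\|\ge\Big(\frac1{n+1}\sum_{t=0}^nh_t^p\Big)^{1/p}\ge\frac1{n+1}\sum_{t=0}^nh_t=h_{n+1}-1\ge\frac{h_n}2\, ,
$$
and $h_n\ge\log(n+1)$.
\end{proof}

We can now put the pieces together.

\begin{proof}[Proof of Theorem \ref{main-theorem}]
Assume first that $1<p<2$. Let $n\ge1$, and take $S$ and $\bB$ from Lemma \ref{key}. Since $d\le2^{2n}$, we may apply Proposition \ref{embedding} with $k=2n$. We obtain a binary group of dimension $D\le C_pn^2$ and a polynomial $\bA(z):=\sum_l\Phi(B_l)z^l$, whose coefficients are convolution operators, such that
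$$
\|\bA(R)\|\le C_p\qquad\text{and}\qquad\|\bA(S)\|\ge\tfrac12\log(n+1)\, .
$$
Apply Lemma \ref{root} with $K=8D$, so that $(1-4/K)^D\ge1/2$. Let $P_n$ be the resulting scalar polynomial and let $T_n:=S^{1/L}$. Then
\begin{equation}\label{final}
\|P_n(R)\|\le C_p\qquad\text{and}\qquad\|P_n(T_n)\|\ge\tfrac14\log(n+1)\, .
\end{equation}
Moreover, there exists $\kappa\ge1$, depending only on $p$, such that
$$
\deg P_n\le(n+1)(8D)^D\le\exp(\kappa n^3)\, .
$$

Each $T_n$ is a contraction on a finite dimensional $\ell^p$-space, so $T:=\bigoplus_{n\ge1}T_n$ is a contraction on $\ell^p(\N)$. Let $N\ge\exp(\kappa^2)$ and $n:=\lfloor(\kappa^{-1}\log N)^{1/3}\rfloor$. Then $n\ge1$, $\deg P_n\le N$ and $\log(n+1)\ge\frac16\log\log N$. Since $\|P_n(T)\|\ge\|P_n(T_n)\|$, the estimate \eqref{main-estimate} follows from \eqref{final}. For the finitely many remaining values of $N$, we take $P=1$ and decrease $c_p$ if necessary.

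\medskip

When $p>2$, we take the transpose of the contraction constructed on $\ell^q(\N)$, where $q=p/(p-1)$. Transposition does not change $\|P(T)\|$. It does not change $\|P(R)\|$ either, because $R^\top=R^{-1}$ is conjugate to $R$ by the reflection of $\Z$.
\end{proof}

\section{Optimality of the logarithmic rate for matrix coefficients}

We prove here Proposition \ref{matrix}. The lower bound is Lemma \ref{key} when $p<2$, and follows by transposition when $p>2$. The upper bound is proved as in the scalar case \cite{Peller82,Haase}. We include the short argument for completeness.

\medskip

Let $T$ be a contraction on an $L^p$-space $Y$. We still write $T$ for $I\otimes T$ on $\ell^p_d\otimes Y$. Let $n\ge1$, let $\bQ$ be a polynomial of degree at most $3n$ with coefficients in $B(\ell^p_d)$, and let $x\in\ell^p_d\otimes Y$. Set $u(j):=T^{4n-j}x$ for $0\le j\le4n$, and $u(j):=0$ for the other $j\in\Z$. Then
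$$
\big((\bQ(R)\otimes I_Y)u\big)(j)=T^{4n-j}\bQ(T)x,\qquad3n\le j\le4n\, .
$$
Each of these $n+1$ vectors has norm at least $\|T^n\bQ(T)x\|$, whence
$$
(n+1)\|T^n\bQ(T)x\|^p\le(4n+1)\|\bQ(R)\|^p\|x\|^p\, .
$$
This shows that
\begin{equation}\label{one-block}
\|\bB(T)\|\le4\|\bB(R)\|\quad\text{whenever }\bB(z)=\sum_{n\le l\le4n}B_lz^l\, .
\end{equation}

Now let $\bB$ be any polynomial of degree at most $N$. For $j\ge1$, let $w_j$ be the trigonometric polynomial such that $\widehat w_j$ vanishes outside $(2^{j-1},2^{j+1})$, equals $1$ at $2^j$ and is affine on $[2^{j-1},2^j]$ and on $[2^j,2^{j+1}]$. It is a combination of two modulated Fej\'er kernels with coefficients $1$ and $1/2$, so $\|w_j\|_1\le3/2$ for the normalized measure on the circle. We have
$$
\bB=B_0+B_1z+\sum_{1\le j\le1+\log_2N}\bB*w_j\, .
$$
For $|\lambda|=1$, the operator $\lambda R$ is isometrically conjugate to $R$. Averaging over $\lambda$, we get $\|B_l\|\le\|\bB(R)\|$ and $\|(\bB*w_j)(R)\|\le\frac32\|\bB(R)\|$. Applying \eqref{one-block} to each $\bB*w_j$ gives $\|\bB(T)\|\le(8+6\log_2N)\|\bB(R)\|$. \qed

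\section{A particular example and some consequences}

If one only wants to contradict \eqref{matsaev}, Lemma \ref{root} is enough. The resulting example also disproves the noncommutative version of Matsaev's conjecture, which goes back to Peller and is studied in \cite{Arhancet}. That version asserts that every contraction $T$ on a noncommutative $L^p$-space satisfies
$$\|P(T)\|\le\|P(R)\otimes I\|_{B(\ell^p(\Z;\mathcal S^p))},$$
where $\mathcal S^p$ is the Schatten class.

\begin{proposition}\label{four-terms}
Let $1<p<2$. For an even integer $K\ge6$, set
$$
A:=2^{-1/p}\begin{pmatrix}1&i\\i&1\end{pmatrix},\qquad
P(z):=2^{-1/p}\Big(\frac i2z+z^2+\frac i2z^3\Big)+z^{K+2}\, .
$$
Then $T:=A^{1/K}$ is a contraction on $\ell^p_{2K}$ and, if $K$ is large enough,
$$
\|P(T)\|>\|P(R)\otimes I\|_{B(\ell^p(\Z;\mathcal S^p))}\ge\|P(R)\|\, .
$$
The same holds for the conjugate exponent, with $T^\top$ in place of $T$.
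\end{proposition}

\begin{proof}
The matrix $A$ is a convolution operator on $\F_2$. The operator $2^{1/p}A\otimes I$ has norm at most $2$ on $\ell^1_2(\mathcal S^1)$ and $\sqrt2$ on $\ell^2_2(\mathcal S^2)$. By interpolation, $A\otimes I$ is a contraction on $\ell^p_2(\mathcal S^p)$, and in particular $A$ is a contraction on $\ell^p_2$. The polynomial $P$ is the one given by \eqref{def-P} for $D=1$ and $\bA(z):=A+zI$.

As $A$ is symmetric, $\bA(A)=A\otimes I+I\otimes A$ maps the identity matrix to $2A$. The columns of $A$ are unit vectors, so $\|\bA(A)\|=2$. By Lemma \ref{root} (ii),
$$\|P(T)\|\ge2(1-4/K)^{1/p}\, .$$

On the other hand, let $W:=A\otimes R^{-1}\otimes I$, a contraction on the uniformly convex space $\ell^p(\F_2\times\Z;\mathcal S^p)$. By Lemma \ref{root} (i), $\|P(R)\otimes I\|\le\|I+W\|$, and this bound does not depend on $K$. If $\|I+W\|$ were equal to $2$, uniform convexity would give unit vectors $u_n$ with $\|Wu_n-u_n\|\to0$, and hence $\|W^2\|=1$. But $A^2=2^{1-2/p}\,i\rho_1$, so $\|W^2\|=2^{1-2/p}<1$. Thus $\|I+W\|<2$, and the result follows for large $K$. The last assertion is obtained by duality.
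\end{proof}

We now come to dilations. It is known that a contraction on $L^p$, $p\ne2$, need not dilate to an isometry of an $L^p$-space, see \cite{Peller81}. Theorem \ref{main-theorem} also rules out the much more flexible \emph{loose dilations} of \cite{ALM}, in which no operator is required to be contractive.

\begin{corollary}
Let $1<p<\infty$, $p\ne2$, and let $T$ be the contraction of Theorem \ref{main-theorem}. Let $Z$ be a quotient of a closed subspace of an $L^p$-space, and let $U$ be an invertible operator on $Z$ with $M:=\sup_{n\in\Z}\|U^n\|<\infty$. There are no bounded operators $\iota:\ell^p(\N)\to Z$ and $\pi:Z\to\ell^p(\N)$ such that $T^n=\pi U^n\iota$ for every $n\ge0$.
\end{corollary}

\begin{proof}
The transference inequality of Coifman and Weiss \cite{CW} states that
$$\|P(U)\|\le M^2\|P(R)\otimes I_Z\|_{B(\ell^p(\Z;Z))}\, .$$
The inequality $\|P(R)\otimes I_Z\|\le\|P(R)\|$ holds for $L^p$-spaces by Fubini's theorem, and it passes to subspaces and quotients. Hence a dilation would give \eqref{weak-matsaev} with $C=M^2\|\pi\|\|\iota\|$.
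\end{proof}

Transference fails in continuous time as well.

\begin{corollary}
Let $1<p<\infty$, $p\ne2$. There exists a $C_0$-semigroup of contractions $(T_t)_{t\ge0}$ on an $L^p$-space for which no constant $C$ satisfies
\begin{equation}\label{continuous}
\Big\|\int_0^\infty b(t)T_t\,dt\Big\|\le C\,\|f\mapsto b*f\|_{B(L^p(\R))},\quad b\in L^1(\R_+)\, .
\end{equation}
\end{corollary}

\begin{proof}
Let $T$ be as in Theorem \ref{main-theorem}. Extend each $f\in L^p([0,1);\ell^p(\N))$ to $(-\infty,1)$ by $f(s-n):=T^nf(s)$, and set $(T_tf)(s):=f(s-t)$ for $0\le s<1$. This defines a $C_0$-semigroup of contractions with $T_n=I\otimes T^n$.

Let $P(z)=\sum_na_nz^n$ and let $\mu$ be the measure with mass $a_n$ at $n$. Convolution by $\mu$ has norm $\|P(R)\|$ on $L^p(\R)=\ell^p(\Z)\otimes L^p([0,1))$. Applying \eqref{continuous} to $b=\mu*(\varepsilon^{-1}\one_{[0,\varepsilon]})$ and letting $\varepsilon\to0$, we would get $\|P(T)\|\le C\|P(R)\|$ for every $P$, a contradiction.
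\end{proof}

\begin{question}
For scalar polynomials of degree at most $N$, the best constant in \eqref{weak-matsaev}, taken over all contractions on $L^p$, lies between $c_p\log\log N$ and $8+6\log_2N$. The second logarithm in the lower bound comes from the exponential size of the matrices in Lemma \ref{key}. Is $\log\log N$ the correct order?
\end{question}

\section{Appendix}

\subsection{Proof of Lemma \ref{technical}}

Set $\mu_1:=\sum_a\|u_a\|_q^q$ and $\mu_2:=\sum_b\|v_b\|_q^q$. We may assume that $\mu_1+\mu_2=1$. Write
$$
U:=m^{-2\tau}\sum_{a\in H_1}u_a,\qquad W:=m^{-4\tau}\sum_{b\in H_2}v_b\, .
$$
We shall see that $\|U\|_q^q\le\mu_1$, that $\|W\|_q^q\le\mu_2$, and that $U$ and $W$ have almost disjoint supports. The identity $2\tau=(q-2)/q$ is used throughout.

\medskip

\noindent\emph{Step 1: a square function estimate.} Fix $y$ and $M$. By \eqref{ranges}, we have $u_a=(-1)^{x\cdot a}c_a$, where $c_a$ does not depend on $x$. As a function of $x$, the sum $\sum_au_a$ has $L^2$-norm $(\sum_a|c_a|^2)^{1/2}$, and its supremum is at most $\sqrt m$ times larger. Hence its $L^q$-norm is at most $m^\tau(\sum_a|c_a|^2)^{1/2}$. Integrating in $y$ and $M$, we get
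\begin{equation}\label{square-function}
\Big\|m^{-2\tau}\sum_au_a\Big\|_q^2\le m^{-2\tau}\Big\|\sum_a|u_a|^2\Big\|_{q/2}\, .
\end{equation}
This holds for every family $(u_a)$ with $u_a$ in the range of $\Pi_a$. By H\"older's inequality, $\sum_a\|u_a\|_q^2\le m^{2\tau}\mu_1^{2/q}$, so \eqref{square-function} gives $\|U\|_q^q\le\mu_1$. Exchanging the roles of $x$ and $y$, and replacing $m$ by $m^2$, we obtain $\|W\|_q^q\le\mu_2$.

\medskip

\noindent\emph{Step 2: $W$ is concentrated on a small set.} By orthogonality and H\"older's inequality,
$$
\|W\|_2^2=m^{-8\tau}\sum_b\|v_b\|_2^2\le m^{-8\tau}\sum_b\|v_b\|_q^2\le m^{-4\tau}\, .
$$
Let $\Gamma:=\{|W|^q>m^{3/2}\}$. Since $\|W\|_q\le1$, the probability of $\Gamma$ is at most $m^{-3/2}$. Outside $\Gamma$ we have $|W|^{q-2}\le m^{3\tau}$, and therefore
\begin{equation}\label{error1}
\|W\one_{\Omega\setminus\Gamma}\|_q^q\le m^{3\tau}\|W\|_2^2\le m^{-\tau}\, .
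\end{equation}

\medskip

\noindent\emph{Step 3: $U$ is small on that set.} Write $u_a=u_a'+u_a''$, where
$$
u_a':=u_a\one_{\{|u_a|^q\le m^{-3/4}\}}\, ,
$$
and let $U=U'+U''$ be the corresponding decomposition. By \eqref{ranges}, $u_a'$ and $u_a''$ are still in the range of $\Pi_a$. We have $|U'|\le m^{1-2\tau}m^{-3/(4q)}=m^{5/(4q)}$, so that
\begin{equation}\label{error2}
\|U'\one_\Gamma\|_q^q\le m^{5/4}\,m^{-3/2}=m^{-1/4}\, .
\end{equation}

To estimate $U''$, set $w_a:=|u_a''|^2$. Where $u_a''\ne0$ we have $|u_a|^{2-q}\le m^{3\tau/2}$. Hence
\begin{equation}\label{mean}
\sum_a\E w_a\le m^{3\tau/2}\sum_a\|u_a\|_q^q\le m^{3\tau/2}\, .
\end{equation}
The function $w_a$ depends only on $y+Ma$. For $a\ne a'$, the pair $(y+Ma,\,M(a+a'))$ is uniformly distributed on $H_2\times H_2$. Thus the random variables $(y+Ma)_{a\in H_1}$ are uniform and pairwise independent.

Equip $H_2$ with the uniform probability and consider the linear map
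$$
(\phi_a)_{a\in H_1}\longmapsto\sum_{a\in H_1}\big(\phi_a(y+Ma)-\E\phi_a\big)
$$
from $\ell^s(H_1;L^s(H_2))$ to $L^s(\Omega)$. Its norm is at most $2$ for $s=1$ and at most $2m$ for $s=\infty$. By pairwise independence, it is at most $1$ for $s=2$. By the Riesz--Thorin theorem, its norm for $s=q/2$ is at most $2m^\theta$, where
$$\theta:=\max(0,1-4/q)<2\tau\, .$$
Since $\sum_a\|w_a\|_{q/2}^{q/2}\le1$, we infer that $\|\sum_a(w_a-\E w_a)\|_{q/2}\le2m^\theta$. Combining this with \eqref{mean}, and with \eqref{square-function} applied to $(u_a'')$, we get
\begin{equation}\label{error3}
\|U''\|_q^2\le m^{-\tau/2}+2m^{\theta-2\tau}\, .
\end{equation}

\medskip

\noindent\emph{Step 4: conclusion.} By Step 1,
$$\|U\one_{\Omega\setminus\Gamma}+W\one_\Gamma\|_q^q\le\mu_1+\mu_2=1\, .$$
Consequently,
$$
\|U+W\|_q\le1+\|W\one_{\Omega\setminus\Gamma}\|_q+\|U'\one_\Gamma\|_q+\|U''\|_q\, .
$$
By \eqref{error1}, \eqref{error2} and \eqref{error3}, the right-hand side is at most $1+Cm^{-\gamma}$, with $C,\gamma>0$ depending only on $p$. \qed

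\end{document}
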